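# On bases of cusp forms from short flats

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of S. Katok, the relative Poincaré series of closed geodesics span the cusp forms on a hyperbolic surface. We prove the analogue in higher rank, with compact maximal flats in place of geodesics, in every even weight $2k\ge4$. It holds for all lattices in $\mathrm{Sp}(2n,\mathbb R)$, $\mathrm{SO}^*(2n)$ $(n\ge5)$ and $\mathrm{SO}(2,2n+1)$, and for the unitary and orthogonal groups of forms over number fields. For congruence groups, such as the Siegel modular groups, flats of size $O(\log k)$ already give a basis, and this order is optimal. For curves, geodesics of length $4\log k+O(1)$ suffice, or $6\log k+O(1)$ if there are cusps, while length $\log k$ is necessary.

## 1. Compact flats

Let $D$ be an irreducible bounded symmetric domain of dimension $d$ and rank $r$. Let $G$ be a connected semisimple Lie group with finite centre, acting transitively on $D$ by holomorphic maps with compact stabilizers. The domain contains *maximal polydiscs* $\Delta\cong\mathbb H^r$, where $\mathbb H$ is the upper half-plane. Every maximal flat of $D$ is a product of geodesics in one of them.

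Let $L$ be a $G$-equivariant holomorphic Hermitian line bundle on $D$. We say that $L$ has *weight* $2k$ if on each factor of $\Delta$ it has the curvature of $K_{\mathbb H}^k$. Throughout, $k\ge2$ is an integer.

For a lattice $\Gamma\subset G$, the *cusp forms* $S(\Gamma,L)$ are the invariant holomorphic sections of bounded pointwise norm. They form a finite dimensional space with the Petersson product. For $D=\mathbb H$ we write $S_{2k}(\Gamma)$.

The curvature of $L$ vanishes on a maximal flat $F$. Thus $L|_F$ has a parallel unit section $s$, unique up to a phase.

**Definition 1.1.** A *Bohr–Sommerfeld flat* (BS flat) is a pair $(F,\Lambda)$, where $\Lambda\cong\mathbb Z^r$ is a subgroup of $\Gamma$ that acts on $F$ as a lattice of translations and fixes $s$. Its *size* is the least $T$ such that $\Lambda$ has a basis of translations of length at most $T$. Its *period* $P_F$ and its *state* $\theta_F\in S(\Gamma,L)$ are defined by
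$$P_F(f)=\int_{\Lambda\backslash F}(f,s)=\langle f,\theta_F\rangle .\tag{1.1}$$

These are the states of Borthwick, Paul and Uribe [BPU]. When $k$ is so large that the Bergman kernel $B$ of $L$ on $D$ is integrable, unfolding expresses them as *relative Poincaré series*
$$\theta_F=\sum_{\gamma\in\Lambda\backslash\Gamma}\gamma^*\int_F B(\,\cdot\,,w)\,s(w)\,dw .$$
We use only (1.1). It shows that a family of states contains a basis if and only if no nonzero cusp form is killed by all the corresponding periods.

**Example 1. Curves.** For $D=\mathbb H$ the BS flats are the closed geodesics, and the states are multiples of Petersson's hyperbolic Poincaré series. Katok [K1] proved that they span, and in [K2] she took up the problem of finite spanning sets.

There are about $e^T/T$ primitive geodesics of length at most $T$, and $\dim S_{2k}(\Gamma)$ grows linearly. So for large $k$ a spanning set must contain a geodesic of length at least $\log k$. Approximate Livšic theorems with a power error term, such as that of [GL], do not reach this order.

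**Example 2. Balls.** Foth and Katok [FK] extended the spanning theorem to closed geodesics in quotients of the complex ball. The proof uses the dynamics of the frame flow.

**Example 3. Siegel space.** Here $F=g\cdot\{i\,\mathrm{diag}(y_1,\dots,y_n)\}$. Up to a constant factor, the period of a Siegel cusp form of weight $2k$ is
$$\int (f|g)\bigl(i\,\mathrm{diag}(y_1,\dots,y_n)\bigr)\,(y_1\cdots y_n)^k\,\frac{dy_1\cdots dy_n}{y_1\cdots y_n},\tag{1.2}$$
taken over a fundamental domain of $g^{-1}\Lambda g$.

In higher rank the dynamical method calls for a Livšic theorem in top degree, of the kind conjectured by A. and S. Katok [KK]. Individual relative Poincaré series are known not to vanish in large weight (see [BPU] and [ILMM]). To our knowledge, however, the spanning problem has remained open for irreducible domains of rank at least two, even for $\mathrm{Sp}(4,\mathbb Z)$.

So there are two questions: do the states of BS flats span, and how small can the flats be taken? Theorem 3.1 answers the second for curves. Theorem 4.1 answers both for the groups listed in the abstract.

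## 2. Periods, traces and first order deformations

Let $\Gamma\subset\mathrm{SL}(2,\mathbb R)$ be a lattice and $f\in S_{2k}(\Gamma)$. Put $V=\mathrm{Sym}^{k-1}\mathbb C^2$, and write $\rho(M)=\mathrm{Sym}^{k-1}M$ for any $2\times2$ matrix $M$. If $M$ has rank one, then $\operatorname{tr}\rho(M)=(\operatorname{tr}M)^{k-1}$.

The matrices
$$N(z)=\begin{pmatrix}z&-z^2\\1&-z\end{pmatrix}$$
satisfy $gN(z)g^{-1}=j(g,z)^2N(gz)$, where $j$ is the usual automorphy factor. Hence the holomorphic form $\eta=f(z)\rho(N(z))\,dz$ satisfies $\gamma^*\eta=\rho(\gamma)\eta\rho(\gamma)^{-1}$. Fix $z_0\in\mathbb H$ and put
$$\dot\rho(\gamma)=\Bigl(\int_{z_0}^{\gamma z_0}\eta\Bigr)\rho(\gamma).$$
This is the Eichler cocycle, written as a first order deformation of $\rho$:
$$\dot\rho(\gamma\gamma')=\dot\rho(\gamma)\rho(\gamma')+\rho(\gamma)\dot\rho(\gamma').\tag{2.1}$$
Its character is
$$\tau(\gamma)=\operatorname{tr}\dot\rho(\gamma)=\int_{z_0}^{\gamma z_0}f(z)\bigl(\operatorname{tr}N(z)\gamma\bigr)^{k-1}dz .\tag{2.2}$$

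The integrand is $\gamma$-invariant, so (2.2) does not depend on $z_0$. The construction is also compatible with conjugation in $\mathrm{SL}(2,\mathbb R)$. There are three cases.

1. If $\gamma$ is elliptic or central, take $z_0$ fixed by $\gamma$. Then $\tau(\gamma)=0$.
2. If $\gamma$ is parabolic, move its fixed point to $\infty$. Then $\tau(\gamma)$ is a multiple of the constant term of $f$, which is $0$.
3. If $\gamma$ is hyperbolic, conjugate it to $\mathrm{diag}(\lambda,\lambda^{-1})$. Then
$$\tau(\gamma)=(\lambda-\lambda^{-1})^{k-1}\int_i^{\lambda^2i}f(z)z^k\,\frac{dz}z,$$
which is a nonzero multiple of the period over the geodesic of $\gamma$.

The interpretation of periods as variations of spectra is known: see Labourie and Wentworth [LW], and Bridgeman, Canary and Labourie [BCL] for rigidity from simple curves. The next statement is an infinitesimal form of the classical argument that the traces of short words determine a representation (compare Pearcy [P]).

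**Proposition 2.1.** *Let $S$ be a symmetric generating set of $\Gamma$ containing $1$. Let $A,B\subset\Gamma$ contain $1$, and suppose that $\rho(A)$ and $\rho(B)$ both span $\operatorname{End}V$. Then the states of the hyperbolic elements of $ASB$ span $S_{2k}(\Gamma)$.*

*Proof.* Suppose that these periods of $f$ vanish, so that $\tau=0$ on $ASB$. Extend $\rho$, $\dot\rho$ and $\tau$ linearly to the group algebra.

Let $x$ be a linear combination of elements of $AS$ with $\rho(x)=0$. By (2.1),
$$0=\tau(x\beta)=\operatorname{tr}\bigl(\dot\rho(x)\rho(\beta)\bigr)\qquad\text{for all }\beta\in B,$$
so $\dot\rho(x)=0$. Thus there is a linear map $\delta$ of $\operatorname{End}V$ with $\delta(\rho(\gamma))=\dot\rho(\gamma)$ for $\gamma\in AS$.

For $\sigma\in S$, the identity
$$\delta(X\rho(\sigma))=\delta(X)\rho(\sigma)+X\dot\rho(\sigma)$$
holds for $X\in\rho(A)$, hence for all $X$. Induction on word length now gives $\delta(\rho(\gamma))=\dot\rho(\gamma)$ on all of $\Gamma$. By (2.1), $\delta$ is a derivation of $\operatorname{End}V$, so $\delta(X)=YX-XY$ for some $Y$.

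The rest is Eichler's argument. The function $\Phi(z)=\int_{z_0}^z\eta-Y$ satisfies $\Phi(\gamma z)=\rho(\gamma)\Phi(z)\rho(\gamma)^{-1}$. Therefore
$$h(z)=\operatorname{tr}\bigl(\Phi(z)\rho(N(z))\bigr)=(-1)^{k-1}\int_{z_0}^zf(w)(z-w)^{2k-2}dw-\operatorname{tr}\bigl(Y\rho(N(z))\bigr)$$
is holomorphic and transforms with weight $2-2k$. The last term is a polynomial of degree at most $2k-2$, so $h^{(2k-1)}$ is a nonzero multiple of $f$.

Moving any cusp to $\infty$ and comparing Fourier series, we see that $h$ is bounded there. Hence the invariant function $(\operatorname{Im}z)^{1-k}|h|$ tends to zero at the cusps and attains its maximum. Its logarithm is strictly subharmonic where $h\ne0$. Thus $h=0$, and so $f=0$. ∎

## 3. Application: short geodesics on curves

Write $|g|=\operatorname{dist}(i,gi)=2\log\|g\|$, where $\|g\|$ is the operator norm. This function is subadditive and bounds the translation length of $g$. For later use we need an estimate that is uniform in coverings.

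**Theorem 3.1.** *Let $\Gamma_0\subset\mathrm{SL}(2,\mathbb R)$ be a lattice containing $-1$. Put $\kappa=4$ if $\Gamma_0$ is cocompact, and $\kappa=6$ otherwise. Let $\Gamma\ni-1$ be a normal subgroup such that every coset contains an element $\gamma$ with $|\gamma|\le R$. Then for every $k\ge2$, the states of the closed geodesics of $\Gamma\backslash\mathbb H$ of length at most*
$$\kappa\log k+C(R+1)$$
*span $S_{2k}(\Gamma)$. The constant $C$ depends only on $\Gamma_0$.*

For $\Gamma=\Gamma_0$ we can take $R=0$.

In the proof, $C$ denotes constants depending only on $\Gamma_0$, and $Q$ denotes quantities between $1$ and $e^{C(R+1)}$. By lattice point counting, the index $m=[\Gamma_0:\Gamma]$ is at most $Ce^R$. By Schreier's lemma, $\Gamma$ has a symmetric generating set $S\ni1$ with $|\sigma|\le2R+C$ for $\sigma\in S$. It remains to choose $A$ and $B$ in Proposition 2.1.

Put $n=k-1$, and use the basis $v_i=e_1^{n-i}e_2^i$ of $V$, where $0\le i\le n$.

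### Curves with cusps

Fix two unipotent elements of $\Gamma_0$ with distinct fixed points, and let $u,l\in\Gamma$ be their $m$th powers. Put
$$A=\{u^il^j\},\qquad B=\{l^ju^i\},\qquad 0\le i,j\le n .$$

To see that $\rho(A)$ spans, conjugate so that $u$ is upper and $l$ lower triangular. Then $E_+=\log\rho(u)$ sends $v_i$ to a nonzero multiple of $v_{i-1}$ for $i>0$, and kills $v_0$. Similarly $E_-=\log\rho(l)$ raises the index and kills $v_n$. By Vandermonde's determinant, $\rho(A)$ has the same span as the $k^2$ operators $E_+^aE_-^b$ with $0\le a,b\le n$.

These operators are independent. Given a linear relation among them, take the least $b$ that occurs and apply the relation to $v_{n-b}$. We get a nontrivial relation among the vectors $E_+^av_n$, which is impossible. The same argument applies to $B$.

Every element of $ASB$ is conjugate to some $u^{i+i'}l^j\sigma l^{j'}$, whose norm is at most $Qk^3$. This proves the theorem with $\kappa=6$.

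### Compact curves

We show that the elements with $|\gamma|\le2\log k+C(R+1)$ span $\operatorname{End}V$. Taking this set for both $A$ and $B$ gives $\kappa=4$. So let $X\in\operatorname{End}V$ be nonzero. We must find such a $\gamma$ with $\operatorname{tr}(X\rho(\gamma))\ne0$.

Choose rotations $r_1,r_2$ that maximize $\bigl|\operatorname{tr}\bigl(X\rho(r_1\,\mathrm{diag}(1,0)\,r_2)\bigr)\bigr|$, and call the maximum $\mu$. Write
$$\varphi(M)=\operatorname{tr}\bigl(X\rho(r_1Mr_2)\bigr)=\sum_{i,j}X_{ij}\,\rho(M)_{ji},\qquad |X_{00}|=\mu .$$

Let $e_\theta=(\cos\theta,\sin\theta)^{\mathsf T}$. Then $\varphi(e_\theta e_{\theta'}^{\mathsf T})$ is a trigonometric polynomial of degree at most $n$ in each variable, bounded by $\mu$ for real arguments. By Bernstein's inequality it is bounded by $\mu\exp\bigl(n|\operatorname{Im}\theta|+n|\operatorname{Im}\theta'|\bigr)$ for complex arguments.

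For complex $x$ with $|x|\le1/(2k)$ we have $(1,x)^{\mathsf T}=(1+x^2)^{1/2}e_\theta$, where $|\theta|\le1/k$ and $|1+x^2|^{n/2}\le2$. Hence
$$\varphi\begin{pmatrix}1&y\\x&xy\end{pmatrix}=\sum_{i,j}X_{ij}\binom nj x^jy^i$$
is bounded by $4e^2\mu\le30\mu$ for $|x|,|y|\le1/(2k)$. Cauchy's estimate gives
$$\binom nj|X_{ij}|\le30\mu\,(2k)^{i+j}.\tag{3.1}$$
In particular $\mu>0$.

Now put $\varepsilon=1/(200k)$ and consider a matrix
$$M=\begin{pmatrix}1&y\\x&z\end{pmatrix},\qquad |x|,|y|\le\varepsilon,\quad|z|\le\varepsilon^2 .\tag{3.2}$$
The entries of $\rho(M)$ are polynomials in $x,y,z$ with nonnegative coefficients. So $|\rho(M)_{ji}|\le\binom nj\varepsilon^{i+j}$, while $\rho(M)_{00}=1$. By (3.1),
$$|\varphi(M)-X_{00}|\le30\mu\,(0.99^{-2}-1)<\mu .$$
Thus $\varphi(M)\ne0$. Since $\varphi$ is homogeneous, it is enough to find a short $\gamma\in\Gamma$ proportional to $r_1Mr_2$, with $M$ as in (3.2).

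Put $a=\mathrm{diag}(t,t^{-1})$, with $t\ge1$ to be chosen. By cocompactness of $\Gamma_0$ and the assumption on cosets, $\Gamma$ contains elements
$$\alpha=r_1ab_1,\qquad\beta=b_2ar_2,\qquad\text{with }\|b_1\|,\|b_2\|\le Q .$$

We join these without cancellation. Take a noncentral $\sigma\in S$. By discreteness of $\Gamma_0$, its traceless part has norm at least $1/C$. By Zariski density and Burnside's theorem, there are fixed $h_1,\dots,h_9\in\Gamma_0$ whose adjoint actions span $\operatorname{End}(\mathfrak{sl}_2)$. Therefore every matrix of norm at most one is a linear combination, with coefficients at most $Q$, of the ten elements $1$ and $h_i\sigma h_i^{-1}$ of $\Gamma$.

Apply this to a multiple of $b_1^{-1}b_2^{-1}$. It follows that for one of the ten elements, say $\omega$, the matrix $w=b_1\omega b_2$ satisfies
$$|w_{11}|\ge1/Q,\qquad\|w\|\le Q .$$
Here $Q$ does not depend on $t$. Then
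$$\gamma=\alpha\omega\beta=r_1\begin{pmatrix}t^2w_{11}&w_{12}\\w_{21}&t^{-2}w_{22}\end{pmatrix}r_2 .$$
For $t^2=200kQ^2$ the middle factor is proportional to a matrix of the form (3.2). Moreover $\|\gamma\|\le t^2Q$, so $|\gamma|\le2\log k+C(R+1)$. This completes the proof of Theorem 3.1. ∎

**Remark 1.** For a fixed compact curve, a bound $C(\Gamma)\log k$ should also be obtainable from a finite Livšic theorem with exponentially small error, as in recent work of DeWitt, Durham, Marshall Reber and O'Hare. Theorem 3.1 gives an absolute coefficient, allows cusps, and is uniform in coverings. We need the last two features below.

## 4. Rational polydiscs and higher rank

From now on $\mathbf G$ is a connected semisimple group over $\mathbb Q$ and $G=\mathbf G(\mathbb R)^0$. Compact factors are allowed. The lattice $\Gamma\subset G\cap\mathbf G(\mathbb Q)$ is arithmetic.

**Definition 4.1.** A *rational polydisc* is a maximal polydisc $\Delta=\mathbb H^r\subset D$ together with commuting connected semisimple $\mathbb Q$-subgroups $\mathbf H_1,\dots,\mathbf H_r$ of $\mathbf G$. We require that $H_j=\mathbf H_j(\mathbb R)^0$ preserves $\Delta$, acts on the $j$th factor as $\mathrm{PSL}(2,\mathbb R)$, and acts trivially on the other factors.

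The kernel of $H_j\to\mathrm{PSL}(2,\mathbb R)$ is compact. So by the theorem of Borel and Harish-Chandra, arithmetic subgroups of $H_j$ map onto Fuchsian lattices.

Moreover, there is an isomorphism
$$L|_\Delta\cong K_{\mathbb H}^k\boxtimes\dots\boxtimes K_{\mathbb H}^k\tag{4.1}$$
of holomorphic Hermitian bundles, equivariant for every $H_j$. Indeed, the quotient of the two sides is flat, so it has a parallel unit section. Each $H_j$ acts on this section by a character, which is trivial because $H_j$ is connected and semisimple.

In the following examples $\mathbf G$ is the restriction of scalars of a classical group over a totally real field $E$, compact at all real places except one, $v_0$. In each case the subgroups become, at $v_0$, the standard block subgroups that define a maximal polydisc.

1. **$\mathrm{Sp}(2n,\mathbb R)$.** The group is the unitary group of a Hermitian form of rank $n$ over a quaternion algebra, possibly split. Diagonalize the form, and take for $\mathbf H_j$ the groups of the $n$ lines.

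2. **$\mathrm{SO}^*(2n)$.** The group comes from a skew-Hermitian form of rank $n$ over a quaternion algebra. Diagonalize the form and group the lines in pairs. We get $r=[n/2]$ subgroups, each equal at $v_0$ to $\mathrm{SO}^*(4)$, which is locally $\mathrm{SL}(2,\mathbb R)\times\mathrm{SU}(2)$.

3. **$\mathrm{SU}(p,q)$ with $p\ge q$, for a Hermitian form over a CM field.** Diagonalize the form, and pair each line that is negative at $v_0$ with a positive one. We get $q$ subgroups equal at $v_0$ to $\mathrm{SU}(1,1)$.

4. **$\mathrm{SO}(2,n)$ with $n\ge3$, for a quadratic form over $E$.** Take a subspace $W$ of dimension five, with signature $(2,3)$ at $v_0$. At each place where $W$ is definite, its determinant has the sign of the form. So by the Hasse–Minkowski theorem the determinant is represented by a vector $w\in W$. The complement of $w$ in $W$ has square determinant, and signature $(2,2)$ at $v_0$. Its spin group is therefore a product of two $E$-forms of $\mathrm{SL}_2$, and we take their images.

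By Margulis's arithmeticity theorem and the classification of classical groups [M, Ch. 18], these examples account, up to commensurability, for all lattices in $\mathrm{Sp}(2n,\mathbb R)$ with $n\ge2$, in $\mathrm{SO}^*(2n)$ with $n\ge5$, and in $\mathrm{SO}(2,n)$ with $n\ge3$ odd. If the periods detect cusp forms for a subgroup of finite index, they also do so for the whole lattice.

### The main result

**Theorem 4.1.** *Suppose that $\mathbf G$ has a rational polydisc.*

1. *For every arithmetic $\Gamma$ and every $L$ of weight $2k\ge4$, the states of BS flats span $S(\Gamma,L)$.*
2. *If $\Gamma$ is a congruence group, then $S(\Gamma,L)$ has a basis of states of BS flats of size at most $C\log k$, where $C$ is independent of $k$ and $L$.*
3. *There is $c>0$ such that, for infinitely many weights, flats of size at most $c\log k$ do not suffice.*

The proof restricts forms to rational translates of a subdomain, a device familiar from Oda [O] and Clozel–Venkataramana [CV].

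*Proof of (1).* Fix $o\in\Delta$, and let $f\ne0$ be a cusp form. By real approximation, $G\cap\mathbf G(\mathbb Q)$ is dense in $G$. So it contains an element $g$ with
$$f(go)\ne0.\tag{4.2}$$
Choose an arithmetic subgroup of $H_j\cap g^{-1}\Gamma g$ for each $j$, and let $\Gamma_j$ be the corresponding Fuchsian lattice.

By (4.1), the restriction of $g^*f$ to $\Delta$ is a cusp form of weight $2k$ for $\Gamma_j$ in the $j$th variable. These spaces are finite dimensional, so the restriction is a nonzero element of
$$S_{2k}(\Gamma_1)\otimes\dots\otimes S_{2k}(\Gamma_r).\tag{4.3}$$

By Theorem 3.1, the periods over closed geodesics span the dual of each factor. Their tensor products span the dual of (4.3). Hence there are hyperbolic elements $\gamma_j\in\Gamma_j$ such that $g^*f$ has nonzero integral over the product of their closed geodesics.

Let $F$ be the image under $g$ of the product of their axes. It is a maximal flat. Lift the $\gamma_j$ to the chosen subgroups and conjugate by $g$. We obtain commuting elements of $\Gamma$, which generate a lattice $\Lambda$ of translations of $F$. By (4.1) they fix the parallel section. Thus $(F,\Lambda)$ is a BS flat, and $P_F(f)\ne0$. ∎

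*Proof of (3).* By a theorem of Tomanov and Weiss [TW], there is a compact subset of $\Gamma\backslash G$ that meets every orbit of a maximal $\mathbb R$-split torus. So every maximal flat has a $\Gamma$-translate meeting a fixed ball in $D$.

If the flat has size at most $T$, a basis of the translated $\Lambda$ moves the centre of this ball by at most $T+O(1)$. There are $e^{O(T+1)}$ such $r$-tuples in $\Gamma$. The group $\Lambda$ determines $F$, since two flats on which it acts by translations are parallel, and parallel maximal flats coincide. Thus the states of flats of size at most $T$ span a space of dimension $e^{O(T+1)}$.

On the other hand, by Hirzebruch–Mumford proportionality [Mu], $\dim S(\Gamma,K_D^m)$ grows like $m^d$ for sufficiently divisible $m$. ∎

Part (2) is proved in the next section. For $n\ge2$, every subgroup of finite index in $\mathrm{Sp}(2n,\mathbb Z)$ is a congruence group. Together with Theorem 3.1 for $n=1$, this gives the following.

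**Corollary 4.1.** *Let $\Gamma$ have finite index in $\mathrm{Sp}(2n,\mathbb Z)$. A Siegel cusp form of weight $2k\ge4$ for $\Gamma$ is determined by its periods (1.2) over compact flats of size at most $C(\Gamma)\log k$.*

## 5. Zero divisors and denominators

To control the size of the flat we must control the element $g$ in (4.2). Fix an embedding $\mathbf G\subset\mathrm{GL}_M$ over $\mathbb Q$. The *denominator* of $g$ is the least positive integer $q$ such that $qg$ and $qg^{-1}$ are integral. In this section, constants are independent of $k$, $L$ and $f$.

**Proposition 5.1.** *The zero divisor $Z$ of a nonzero cusp form $f$ of weight $2k$ has volume $O(k)$ in any fixed ball of $D$.*

*Proof.* Passing to a fixed subgroup of finite index, we may assume that $\Gamma$ is torsion free. Normalize $f$ so that $u=\log|f|\le0$. Let $\nu$ be the volume measure of $Z$ on $\Gamma\backslash D$, counted with multiplicities. The Poincaré–Lelong formula gives
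$$\nabla^2u=c_1\nu-c_2k,$$
where $\nabla^2$ is the Laplacian and $c_1,c_2>0$ are constants. The function $u_a=\max(u,-a)$ is bounded, and $\nu_a=\nabla^2u_a+c_2k$ is a positive measure.

Exhaust $\Gamma\backslash D$ by compact sets, and average their indicator functions with a fixed smooth, compactly supported radial probability kernel on $D$. We get compactly supported functions $\chi_m\to1$ with $0\le\chi_m\le1$. Their Laplacians are uniformly bounded, and are supported on sets whose volume tends to zero. Hence
$$\int\chi_m\,d\nu_a=\int u_a\nabla^2\chi_m+c_2k\int\chi_m\ \longrightarrow\ c_2k\operatorname{Vol}(\Gamma\backslash D).$$
So every $\nu_a$ has this total mass. As $a\to\infty$, the measures $\nu_a$ converge to $c_1\nu$ as distributions. Thus $\nu$ has total mass $O(k)$. A fixed ball of $D$ maps to the quotient with bounded multiplicity, and the claim follows. ∎

**Proposition 5.2.** *The element $g$ in (4.2) can be chosen with denominator at most $k^C$.*

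*Proof.* A connected linear group over $\mathbb Q$ is unirational [B, 18.2]. Take a dominant $\mathbb Q$-rational map $\psi\colon\mathbb A^m\to\mathbf G$. After rational translations in the source and the target, $\psi$ is regular and submersive at $0$, with $\psi(0)=1$.

Then $t\mapsto\psi(t)o$ is a Lipschitz map on a small cube about $0$ in $\mathbb R^m$, and its image contains a ball about $o$. For a large integer $p$, apply this map to the points of $p^{-1}\mathbb Z^m$ in the cube. The images are $O(1/p)$-dense in the ball. The corresponding elements $\psi(t)$ lie in $G\cap\mathbf G(\mathbb Q)$ and have denominator at most $p^C$.

Suppose that $f$ vanishes at all these points. Then a fixed ball contains at least $cp^{2d}$ disjoint balls of radius $1/p$ centred on $Z$. By Lelong's inequality, $Z$ has volume at least $cp^{2-2d}$ in each of them. Proposition 5.1 gives $p^2=O(k)$. So it is enough to take for $p$ a large constant times $\sqrt k$. ∎

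We also use property $(\tau)$ for congruence subgroups [C]. For a fixed finite generating set of $\mathbf H_j(\mathbb Z)\cap H_j$, the Cayley graphs of its quotients by the principal congruence subgroups of level $N$ form a family of expanders. In particular they have diameter $O(\log N)$. This is usually stated for simply connected groups, and the general case follows by passing to the simply connected cover. In our case, type $A_1$, it goes back to Selberg, Gelbart–Jacquet and Jacquet–Langlands.

*Proof of Theorem 4.1 (2).* Suppose that $\Gamma$ contains the principal congruence subgroup of $G$ of level $N_0\ge2$. Given $f\ne0$, choose $g$ by Proposition 5.2, with denominator $q$. Put $N=N_0q^2$, so that $N\le k^C$. Then $g^{-1}\Gamma g$ contains the principal congruence subgroup of level $N$ of every $H_j$. Use these subgroups to define the $\Gamma_j$ in the proof of (1).

Each $\Gamma_j$ is normal in a fixed Fuchsian lattice, the image of $\mathbf H_j(\mathbb Z)\cap H_j$. By property $(\tau)$, every coset has a representative of word length $O(\log N)$. So Theorem 3.1 applies to the preimages in $\mathrm{SL}(2,\mathbb R)$, with $R=O(\log k)$.

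Hence the dual of each factor of (4.3) is already spanned by the periods over geodesics of length $O(\log k)$. We can therefore choose all the $\gamma_j$ of such length. The resulting BS flat has size $O(\log k)$, and $P_F(f)\ne0$. The states of such flats thus span $S(\Gamma,L)$, and so contain a basis. ∎

**Remark 2.** The method needs a rational polydisc. It says nothing about irreducible lattices in products, such as the Hilbert modular groups, or about the groups $\mathrm{SU}_1$ of division algebras of odd prime degree with an involution of the second kind. Also, Theorem 3.1 determines the order of the necessary length but not its coefficient, which lies between $1$ and $\kappa$.
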